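# Frozen Flows and Faster Dynamic Minimum $s,t$-Cuts

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the problem of maintaining an exact minimum $s,t$-cut in a simple undirected graph under edge insertions and deletions. The best known update time is $n^{3/2+o(1)}$, due to Kenneth-Mordoch and Krauthgamer [STOC 2026]. This bound is a natural barrier, because a maximum flow in a simple graph may need $\Omega(n^{3/2})$ edges.

We break the barrier with a randomized algorithm whose worst-case update time is $n^{23/16+o(1)}$, even against an adaptive adversary. More generally, if the maximum flow value never exceeds $w$, the update time is $n^{1+o(1)}w^{7/16}$, whereas the flow may have $\Omega(n\sqrt w)$ edges.

The algorithm keeps most of a maximum flow *frozen* and inspects frozen edges only when a search for an augmenting path gets stuck. Our main structural result is that, after suitable preprocessing, this happens only a few times per search.

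## 1 Introduction

Maximum flow can now be computed in almost-linear time, but much less is known about maintaining its exact value as the graph changes. We consider the most basic version of this question. The input is a simple unweighted undirected graph $G$ with $n$ vertices, $m$ edges and two fixed vertices $s,t$. After every edge insertion or deletion, we must report a minimum $s,t$-cut and its value $\lambda(G)$.

A single update changes $\lambda(G)$ by at most one, so an augmenting-path search gives update time $O(m)$ [GK21]. For dense graphs this was recently improved as follows.

**Theorem 1.1 (Kenneth-Mordoch and Krauthgamer [KK26a]).** *A Gomory-Hu tree of a simple graph, and hence a minimum $s,t$-cut, can be maintained deterministically in $n^{3/2+o(1)}$ worst-case time per update.*

Their algorithm maintains a sparsifier with about $n^{3/2}$ edges and runs a static algorithm on it after each update. To our knowledge, no faster algorithm was known even for the value of a single pair.

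**Below $n^{3/2}$?** The obstacle to further progress is the size of the flow. An acyclic flow of value $w$ in a simple graph has $O(n\sqrt w)$ edges, and this is tight [KL98].

**Observation 1.2 (Dense Flows [KL98]).** *For every perfect square $w\le n$, there is a simple graph with $O(n)$ vertices, $\Omega(n\sqrt w)$ edges and $\lambda=w$, in which every maximum flow uses every edge.*

*Proof.* Take $\lfloor n/\sqrt w\rfloor+1$ layers of $\sqrt w$ vertices each, and join consecutive layers completely. Join $s$ to each vertex of the first layer by $\sqrt w$ paths of length two, and do the same for $t$ and the last layer. Sending one unit forward on every edge gives a flow of value $w$, and every edge lies in a cut of value $w$. ∎

In this graph no edge can be deleted without changing $\lambda$, and none can be contracted without destroying a minimum cut. Beating $n^{3/2}$ therefore requires answering each update without reading most of the flow.

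### 1.1 Faster Dynamic Minimum $s,t$-Cut

Throughout, a *cut* is a vertex set $S$ with $s\in S$ and $t\notin S$, and $\delta_G(S)$ is the number of edges crossing it. The intersection of all minimum cuts is a minimum cut, which we call the *minimal* one. The notation $\hat O(\cdot)$ hides $n^{o(1)}$ factors. "With high probability" means with probability $1-n^{-c}$ for any desired constant $c$.

**Theorem 1.3 (Faster Dynamic Minimum $s,t$-Cut).** *Let $G$ be a simple graph undergoing edge insertions and deletions, and let $1\le w\le n$ be a given bound such that $\lambda(G)\le w$ at all times. There is a randomized algorithm with preprocessing time $\hat O(m+nw^{5/8})$ and worst-case update time $\hat O(nw^{7/16})$ that reports, after every update, the value $\lambda(G)$, the minimal minimum cut, and the edges crossing it. With high probability all answers are correct over polynomially many updates, even against an adaptive adversary.*

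The bound $w=n$ holds in every simple graph, which gives update time $n^{23/16+o(1)}$ unconditionally. Unlike Theorem 1.1, our result is randomized and concerns a fixed pair. It does not maintain an explicit maximum flow of $G$.

### 1.2 Technical Overview

The algorithm works in phases of $k$ updates. At the start of a phase it computes a maximum flow and *freezes* most of its edges. A search for an augmenting path first ignores the frozen edges. When it gets stuck at a set $S$, it finds the frozen residual edges that leave $S$ and continues along them. Expander decomposition lets us find these edges in $\hat O(n)$ time. The difficulty is that the search could get stuck once for every layer in a graph like that of Observation 1.2. Three ingredients prevent this.

1. **Few clusters are mixed.** We group the dense part of the flow into expanders of minimum degree $d$, called clusters. Since the graph is simple, a stuck set that splits a cluster in a nontrivial way cuts about $d^2$ of its edges. So it splits only about $w/d^2$ clusters.

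2. **Profiles have small certificates.** For a flow path $Q$, the *profile* of $Q$ records the cheapest way to cut $Q$ at each of its edges. We show that $O(kn)$ edges certify the entire profile up to $2k+1$ above the optimum, and that one minimum-cost flow finds them. We leave these edges unfrozen for a few sampled paths that together meet all clusters.

3. **Profiles change in few places.** One update shifts a profile by one on at most two intervals, whichever edges are frozen.

If a search gets stuck many times, we exhibit two frozen sets whose profiles along some sampled path alternately agree and disagree many times. By the second ingredient, they agreed at all these positions when the phase began. By the third, $k$ updates cannot create so many alternations.

### 1.3 Related Work

For $\lambda\le(\log n)^{o(1)}$, exact $s,t$-connectivity can be maintained in $n^{o(1)}$ time [JS21]. With insertions only, exact maximum flow in unweighted graphs takes $n^{5/2+o(1)}$ total time [GH23]. Faster algorithms are known if approximation is allowed [GRST21, GKP+26], and for the global minimum cut [KK26b]. Under the OMv conjecture, the exact $s,t$ problem requires polynomial time per operation [HKNS15].

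Several of our tools are known. We start from the sparse flows of Karger and Levine [KL98] and the forests of Nagamochi and Ibaraki [NI92], and we rebuild periodically as in [KK26a]. Sampling residual edges to speed up augmenting-path searches goes back to [KL15]. The first ingredient above adapts an argument of Abboud, Krauthgamer and Trabelsi [AKT22], which has its roots in [KT19]: in a simple graph, one vertex with many neighbors on its own side forces that side of an expander to have large demand. The uncrossing behind the third ingredient is the standard one from parametric submodular minimization [Top78, GGT89].

## 2 Sparse Flows and Clusters

This section describes the structure built at the start of a phase.

### 2.1 Preliminaries

We use three deterministic algorithms.

**Theorem 2.1 (Minimum-Cost Flow [BCK+23]).** *In a directed graph with $m$ arcs and polynomially bounded integral capacities, costs and demands, an optimal integral flow can be computed in $m^{1+o(1)}$ time.*

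**Theorem 2.2 (Dynamic Spanning Forest [CGL+20]).** *A maximal spanning forest of an $n$-vertex graph can be maintained in $n^{o(1)}$ time per edge insertion or deletion.*

**Theorem 2.3 (Expander Decomposition [LS21, Corollary 2.5]).** *There is $\phi=n^{-o(1)}\le 1$ with the following property. Given a graph with $O(n)$ nodes, $m$ edges and polynomially bounded positive integer demands $\mathbf d$ on its nodes, one can partition the nodes in $\hat O(m+n)$ time so that:*

- *the number of edges between different parts is at most one eighth of the total demand; and*
- *for every part $P$ and every $U\subseteq P$, at least $\phi\cdot\min\{\mathbf d(U),\mathbf d(P\setminus U)\}$ edges join $U$ to $P\setminus U$.*

**Parameters.** Let $C$ be a sufficiently large constant, and set
$$
k=4\lceil w^{3/16}\rceil,\quad K=2k+1,\quad \gamma=\lceil C\phi^{-1}\ln n\rceil,\quad d=\lceil\gamma w^{7/16}\rceil,\quad p=\frac{\gamma}{d},\quad \rho=\frac{\gamma}{d^2}.
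$$
We may assume $\gamma\ge16$. Then
$$
d\ge 2k,\qquad p\le w^{-7/16},\qquad k/p\le 16w,\qquad k\rho\le 1/2. \tag{1}
$$

### 2.2 The Sparse Graph

A *phase* consists of at most $k$ updates. Let $G_\tau$ be the graph after $\tau$ updates of the phase, and let $\lambda_0=\lambda(G_0)$.

Fix an integral acyclic maximum flow $f_0$ of $G_0$, and let $A$ be the set of edges it uses, oriented along the flow. Decompose $A$ into $\lambda_0$ arc-disjoint $s$–$t$ paths, called *flow paths*. Fix also a topological order of $(V,A)$ that starts with $s$ and ends with $t$.

An arc $(x,y)\in A$ is *backward* for a cut $S$ if $x\notin S$ and $y\in S$. For $B\subseteq A$, let $\beta_B(S)$ be the number of backward arcs in $B$, and let $\delta_B(S)$ be the number of arcs of $B$ with exactly one endpoint in $S$. Flow conservation gives
$$
\delta_A(S)=\lambda_0+2\beta_A(S). \tag{2}
$$

Let $N$ be the union of $K$ maximal spanning forests removed one after another from $G_0-A$. Let $H_0$ be the undirected graph with edge set $A\cup N$. We obtain $H_\tau$ by applying the updates to $H_0$, ignoring deletions of absent edges.

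**Lemma 2.4.** *We have $|A|\le 2n\sqrt w$. For every $\tau\le k$, the graphs $G_\tau$ and $H_\tau$ have the same minimum cuts, and these cuts are crossed by the same edges in both graphs.*

*Proof.* Define the length of an arc as the distance between its endpoints in the topological order. Each prefix of the order is crossed by at most $w$ arcs, so the total length is at most $nw$. Hence at most $n\sqrt w$ arcs are longer than $\sqrt w$. Since the graph is simple, there are at most $n\sqrt w$ other arcs.

Clearly $H_\tau\subseteq G_\tau$. Suppose a cut $S$ is crossed by an edge of $G_\tau\setminus H_\tau$. This edge has not been updated, so it lies in $G_0\setminus H_0$, and all $K$ forests cross $S$. Therefore
$$
\delta_{G_\tau}(S)\ge\delta_{H_\tau}(S)\ge\lambda_0+K-\tau>\lambda_0+\tau\ge\lambda(G_\tau)\ge\lambda(H_\tau).
$$
So $S$ is minimum in neither graph. On all other cuts the two graphs agree. ∎

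### 2.3 Clusters

View $A$ as a simple bipartite graph in which the arc $(x,y)$ joins a *tail node* $x^{\rm out}$ to a *head node* $y^{\rm in}$. For $X\subseteq A$, the nodes of $X$ are those incident to its arcs. The *volume* of a set of nodes is the sum of their degrees in $X$.

**Lemma 2.5 (Clusters).** *In $\hat O(n\sqrt w)$ time we can partition $A$ into $\hat O(nd)$ loose arcs and a family of clusters, with $O(n\log n)$ nodes in total, such that in every cluster $X$:*

1. *every node has degree at least $d$; and*
2. *every bipartition of the nodes is crossed by at least $\phi$ times the smaller of its two volumes.*

*Moreover, $|X|\ge d^2$, and at least $\phi|X|/2$ different flow paths contain an arc of $X$.*

*Proof.* Suppose $m'\ge n\lceil d/\phi\rceil$ arcs remain. Apply Theorem 2.3 to their bipartite graph, giving each node a demand equal to its degree plus $\lceil d/\phi\rceil$. The arcs inside each part with at least two nodes form a cluster. Property 2 is immediate, and property 1 follows by taking $U$ to be a single node. At most $(2m'+2n\lceil d/\phi\rceil)/8\le m'/2$ arcs run between parts, and we repeat on them. After $O(\log n)$ iterations, we declare the remaining arcs loose.

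By simplicity and property 1, each side of the bipartite graph $X$ has between $d$ and $|X|/d$ nodes. Thus $|X|\ge d^2$, and the two nodes of any vertex have total volume at most $2|X|/d\le|X|/2$.

The total volume is $2|X|$, so some prefix of the topological order splits the nodes of $X$ into two sets of volume at least $|X|/2$ each. At least $\phi|X|/2$ arcs of $X$ cross this prefix. They lie on different flow paths, because a flow path crosses a prefix only once. ∎

Everything so far is deterministic. We now make two random choices.

- Let $\mathcal Q$ contain each flow path independently with probability $\rho$.
- Let $R$ contain each arc of each cluster independently with probability $p$. In addition, for every node of every cluster, put $d$ of its incident arcs in that cluster into $R$.

Define the *budget* of a cluster to be $b(X)=\lceil |X|/d^2\rceil$.

**Lemma 2.6 (Sampling).** *With high probability:*

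1. *$|\mathcal Q|=\hat O(w^{1/8})$ and $|R|=\hat O(nw^{7/16})$;*
2. *every cluster $X$ shares an arc with at least $b(X)$ paths of $\mathcal Q$; and*
3. *every cluster $X$ and cut $S$ satisfy $\beta_X(S)\le\delta_X(S)/4+(2/p)\,\beta_{R\cap X}(S)$.*

*Proof.* Item 1 follows from Chernoff's bound. So does item 2, since by Lemma 2.5 the expected number of such paths is at least $\rho\phi|X|/2\ge (C/2)(|X|/d^2)\ln n$.

For item 3 we count cuts as in [Kar99]. The three quantities depend only on the bipartition that $S$ induces on the nodes of $X$. We may assume $\beta_X(S)>\delta_X(S)/4$, so this bipartition is nontrivial. Let $a\ge1$ be the number of nodes on its side of smaller volume. Then $\delta_X(S)\ge\phi da$, and so $p\beta_X(S)\ge (C/4)a\ln n$.

The probability that fewer than $p\beta_X(S)/2$ backward arcs are sampled is therefore at most $n^{-Ca/32}$. There are at most $2(2n)^a$ bipartitions with a given $a$. A union bound over bipartitions and clusters completes the proof. ∎

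In Sections 3 and 4 we assume that the conclusions of Lemma 2.6 hold.

## 3 Profiles of Flow Paths

Call a cut *valid* if no arc of any path in $\mathcal Q$ is backward for it. Valid cuts are closed under union and intersection. The algorithm will optimize over valid cuts only, and Section 5 shows that this suffices.

Let $Q=(q_0,\dots,q_\ell)\in\mathcal Q$. A valid cut meets $Q$ in a prefix $\{q_0,\dots,q_i\}$ with $0\le i<\ell$, and we call $i$ its *position* on $Q$. Every position occurs, as the prefixes of the topological order show.

Say that $\Phi\subseteq A$ is *untouched at time $\tau$* if none of the first $\tau$ updates involves its edges. For such $\Phi$, define
$$
\operatorname{val}_{\tau,\Phi}(S)=\delta_{H_\tau}(S)-2\beta_\Phi(S).
$$
This is the value of $S$ when the flow on $\Phi$ is held fixed. Indeed, an arc $(x,y)\in\Phi$ contributes $\mathbf 1[x\in S]-\mathbf 1[y\in S]$. In particular, $\operatorname{val}_{\tau,\Phi}$ is submodular. By (2),
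$$
\operatorname{val}_{0,\Phi}(S)=\lambda_0+2\beta_{A\setminus\Phi}(S)+\delta_N(S). \tag{3}
$$

**Definition 3.1 (Profile).** The *profile* of $Q\in\mathcal Q$ is the function
$$
T^Q_{\tau,\Phi}(i)=\min\{\operatorname{val}_{\tau,\Phi}(S): S\text{ is valid and has position } i \text{ on } Q\}.
$$

Enlarging $\Phi$ can only lower the profile. The next lemma shows that a small set of arcs, if kept out of $\Phi$, preserves all low values of the initial profile.

**Lemma 3.2 (Certificates).** *For every $Q\in\mathcal Q$, we can compute in $\hat O(n\sqrt w)$ time a set $\Gamma_Q\subseteq A$ of at most $Kn$ arcs such that, for every $\Phi\subseteq A\setminus\Gamma_Q$ and every $i$,*
$$
T^Q_{0,\Phi}(i)\ \ge\ \min\{T^Q_{0,\emptyset}(i),\ \lambda_0+K\}.
$$

*Proof.* Let $a_i=\min\{T^Q_{0,\emptyset}(i)-\lambda_0,\,K\}\ge0$ and $M=Kn+1$. Build a network on $V$ with three kinds of arcs.

- *Ordinary arcs*, of cost $1$. These are the reversal of each arc of $A$, with capacity $2$, and both orientations of each edge of $N$, with capacity $1$.
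- *Free arcs*, of cost $0$ and infinite capacity. These are the reversals of the arcs of all paths in $\mathcal Q$.
- *Reward arcs* $(q_{i+1},q_i)$ for $0\le i<\ell$, of cost $-M$ and capacity $K$.

Consider a valid cut $S$ with position $i$. Only ordinary arcs leave it, and their total capacity is $\operatorname{val}_{0,\emptyset}(S)-\lambda_0$ by (3). The $i$-th reward arc enters it. Hence every circulation sends at most $a_i$ units on the $i$-th reward arc.

We claim that some circulation attains all these bounds simultaneously while sending at most $Kn$ units in total on ordinary arcs.

Remove the reward arcs and give $q_i$ the supply $a_i-a_{i-1}$, where $a_{-1}=a_\ell=0$. By Gale's theorem [Gal57], these supplies can be routed integrally provided that the total supply of every vertex set $U$ is at most the capacity leaving $U$. If that capacity is finite, then $U$ meets every path of $\mathcal Q$ in a prefix. If its prefix of $Q$ is empty or is all of $Q$, the supply is zero. Otherwise $U$ is a valid cut with some position $i$, and its supply is $a_i$, which is at most the capacity leaving it. So the supplies can be routed.

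Say that a path from $q_g$ to $q_h$ *covers* $i$ if $g\le i<h$. Decomposing the routing gives a family of paths between vertices of $Q$ that respects the capacities and covers each $i$ at least $a_i$ times. Choose such a family with as few paths as possible. Then each of its paths goes from some $q_g$ to some $q_h$ with $g<h$.

No vertex $v$ lies on more than $K$ paths of this family. Otherwise, split all paths through $v$ at $v$. For $j=1,\dots,K$, join the initial part with the $j$-th earliest start to the final part with the $j$-th latest end, and discard the remaining parts. The number of new walks that cover $i$ is the minimum of three numbers:

- $K$;
- the number of old paths through $v$ that start at an index at most $i$; and
- the number of old paths through $v$ that end at an index greater than $i$.

Thus either $K\ge a_i$ new walks cover $i$, or the coverage of $i$ has not decreased. Shortening the walks to paths gives a smaller family, a contradiction.

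The family therefore has total length at most $Kn$. Close each of its paths by returning along $Q$. From $q_{i+1}$ to $q_i$, send $a_i$ of the returning units on the reward arc and the rest on the parallel free arc. This proves the claim. The resulting circulation sends at most $2Kn$ units on each free arc, so we may cap the free capacities at $2Kn$.

Now compute an integral minimum-cost circulation by Theorem 2.1. Its cost is at most $Kn-M\sum_i a_i$. Since $M>Kn$, it sends exactly $a_i$ units on the $i$-th reward arc for every $i$, and at most $Kn$ units on ordinary arcs. Let $\Gamma_Q$ consist of the arcs of $A$ whose ordinary reversal carries flow.

At least $a_i$ units enter any valid cut $S$ with position $i$, and they must leave on ordinary arcs. Hence $2\beta_{\Gamma_Q}(S)+\delta_N(S)\ge a_i$, and (3) gives the lemma. ∎

A *breakpoint* of a function $F$ on positions is an index $i$ with $F(i)\ne F(i+1)$.

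**Lemma 3.3 (Few Breakpoints).** *If $\Phi$ is untouched at time $\tau$, then $T^Q_{\tau,\Phi}-T^Q_{0,\Phi}$ has at most $4\tau$ breakpoints.*

*Proof.* It suffices to show that the profiles before and after one update differ by a function with at most four breakpoints. If the update does not change $H_\tau$, there is nothing to prove. Otherwise let $uv$ be the updated edge, and let $g$ be the function $\operatorname{val}_{\cdot,\Phi}$ at whichever of the two times $uv$ is present. The function at the other time equals $g-1$ on cuts that separate $u$ and $v$, and equals $g$ elsewhere.

Let $\mathcal M_i$ be the family of minimizers of $g$ among valid cuts with position $i$. Since $g$ is integral, removing $uv$ lowers the profile at $i$ by one if some member of $\mathcal M_i$ separates $u$ and $v$, and leaves it unchanged otherwise. So it suffices to show that
$$
I_{uv}=\{i:\text{some } S\in\mathcal M_i \text{ has } u\in S,\ v\notin S\}
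$$
is an interval. By symmetry, so is $I_{vu}$.

If $S\in\mathcal M_i$, $S'\in\mathcal M_j$ and $i\le j$, then $S\cap S'$ has position $i$ and $S\cup S'$ has position $j$. By submodularity, $S\cap S'\in\mathcal M_i$ and $S\cup S'\in\mathcal M_j$.

Now let $i\le j\le l$, and suppose $S\in\mathcal M_i$ and $S''\in\mathcal M_l$ both contain $u$ and omit $v$. For any $S'\in\mathcal M_j$, the cut $(S\cup S')\cap S''$ belongs to $\mathcal M_j$, contains $u$ and omits $v$. Hence $j\in I_{uv}$. ∎

## 4 Augmenting a Frozen Flow

Let $D_\tau$ be the network consisting of the undirected unit-capacity edges of $H_\tau$ and the following separate arcs of infinite capacity:

- the reversal of every arc of every path in $\mathcal Q$; and
- the arcs $(v,s)$ for all $v\neq s$, and $(t,v)$ for all $v\ne t$.

The cuts of finite capacity in $D_\tau$ are exactly the valid cuts, and their capacity is $\delta_{H_\tau}$. This section proves the following.

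**Theorem 4.1.** *Given the structures of Sections 2 and 3, and after $\hat O(n\sqrt w)$ further time, each update of the phase can be processed in $\hat O(nw^{7/16})$ time, returning the minimal minimum cut of $D_\tau$ and the edges of $H_\tau$ that cross it.*

### 4.1 The Algorithm

We maintain an integral maximum flow $f$ in $D_\tau$ and an untouched set $\Phi\subseteq A$ of *frozen* arcs on which $f$ agrees with $f_0$. Initially $f=f_0$. This flow is maximum in $D_0$, because a minimum cut of $H_0$ has no backward arcs and is therefore valid. Initially $\Phi$ consists of all cluster arcs outside $R\cup\bigcup_{Q\in\mathcal Q}\Gamma_Q$, and afterwards it only shrinks.

A frozen arc $(x,y)$ gives rise to just one residual arc, namely $(y,x)$, of capacity $2$. We say that this residual arc *comes from* $(x,y)$. It leaves a cut exactly when $(x,y)$ is backward for that cut.

**Updates.** First remove the updated edge from $\Phi$ if it is there. An inserted edge gets zero flow. If a deleted edge carried a unit from $x$ to $y$, add one unit on the infinite arc $(x,s)$ unless $x=s$, and one on the infinite arc $(t,y)$ unless $y=t$. This restores conservation and lowers the value $|f|$ by one.

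In all cases, $f$ is now within one unit of the maximum. Search for an augmenting path. If one is found, augment by one unit, unfreeze the arcs that the path uses, and search once more.

**Searching.** At the start of a search, the *usable* arcs are the residual arcs that do not come from $\Phi$, and every cluster has a counter equal to zero. Round $j=1,2,\dots$ is as follows.

1. Continue a graph search from $s$ along usable arcs. If it reaches $t$, return the path found. Otherwise let $S_j$ be the set reached.
2. Compute the set $B_j$ of frozen arcs that are backward for $S_j$. If $B_j=\emptyset$, return $S_j$.
3. Make the residual arcs coming from $B_j$ usable, and increment the counter of each cluster that meets $B_j$.
4. If the counter of a cluster $X$ has just reached $b(X)$, *open* $X$ by making usable all residual arcs that come from its frozen arcs.

If the search returns a set, then this set is exactly the set of vertices reachable from $s$ in the residual graph. It is therefore the minimal minimum cut of $D_\tau$. It remains to bound the running time.

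### 4.2 Few Clusters Are Mixed

Fix one search, at time $\tau\le k$. For $\Psi\subseteq\Phi$, call a cut *$\Psi$-closed* if every residual arc leaving it comes from $\Psi$. Every $S_j$ is $\Phi$-closed, and every $\Psi$-closed cut is $\Phi$-closed.

The capacity of a cut equals $|f|$ plus the residual capacity leaving it. So for every valid cut $S$, the quantity $\operatorname{val}_{\tau,\Psi}(S)-|f|$ is the residual capacity leaving $S$ on arcs that do not come from $\Psi$. Infinite arcs are always residual, and thus closed cuts are valid. It follows that
$$
\operatorname{val}_{\tau,\Psi}(S)\ge|f|\ \text{ for all valid } S,\ \text{ with equality if and only if } S \text{ is } \Psi\text{-closed}. \tag{4}
$$

A minimum cut of $H_0$ is valid, so $|f|\le\lambda_0+\tau$. Each update changes the value of a cut by at most one. Hence every $\Phi$-closed cut $S$ satisfies
$$
\operatorname{val}_{0,\Phi}(S)\le\lambda_0+2k,\qquad\text{and so, by (3),}\qquad \beta_{A\setminus\Phi}(S)\le k. \tag{5}
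$$

A cluster is *behind* a cut $S$ if the tails of all its arcs are in $S$. It is *ahead of* $S$ if the heads of all its arcs are outside $S$. It is *mixed* for $S$ if it is neither. In particular, a cluster containing a backward arc is mixed. Let
$$
r=\left\lceil \frac{260\,w}{\phi d^2}\right\rceil=O(w^{1/8}).
$$

**Lemma 4.2.** *Every $\Phi$-closed cut $S$ has $\delta_A(S)\le130w$, and at most $r$ clusters are mixed for it.*

*Proof.* Loose arcs and arcs of $R$ are never frozen. Summing Lemma 2.6(3) over the clusters, and using (2) and (5), gives
$$
\beta_A(S)\le\frac{\delta_A(S)}4+\frac2p\,\beta_{A\setminus\Phi}(S)\le\frac{\lambda_0+2\beta_A(S)}4+\frac{2k}p.
$$
Thus $\delta_A(S)=\lambda_0+2\beta_A(S)\le2\lambda_0+8k/p\le130w$ by (1).

Let $X$ be mixed, so it has a head $y\in S$ and a tail $x\notin S$. At least $d$ arcs of $R\cap X$ enter $y$, and by (5) at most $k\le d/2$ of them are backward. The others have their tails in $S$, and these tails are distinct because the graph is simple. Each of them has degree at least $d$ in $X$. So the nodes of $X$ in $S$ have volume at least $d^2/2$.

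The same argument, applied to the arcs of $R\cap X$ leaving $x$, shows that the nodes outside $S$ have volume at least $d^2/2$. Hence $\delta_X(S)\ge\phi d^2/2$. Clusters are arc-disjoint, so at most $r$ of them are mixed. ∎

### 4.3 Few Rounds Suffice

The next lemma is the heart of the analysis.

**Lemma 4.3.** *A search has $O(|\mathcal Q|\,kr+1)=\hat O(w^{7/16})$ rounds.*

*Proof.* Let $L$ be the number of rounds with $B_j\neq\emptyset$, and assume $L\ge1$. The search has $L+1$ rounds, and $S_1\subset\dots\subset S_L$.

We first choose arcs $e_j=(x_j,y_j)\in B_j$ such that, for each $j\ge2$, there is a residual path from $x_{j-1}$ to $y_j$ inside $S_j\setminus S_{j-1}$. Pick $e_L\in B_L$ arbitrarily, and suppose $e_j$ has been chosen for some $j\ge2$.

We have $y_j\notin S_{j-1}$. Otherwise $e_j$ would belong to $B_{j-1}$, which would put $x_j$ in $S_j$. Take a residual path from $s$ to $y_j$ inside $S_j$. Its last arc leaving $S_{j-1}$ comes from an arc of $B_{j-1}$, and we let $e_{j-1}$ be that arc.

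Concatenating these paths with the residual arcs $(y_j,x_j)$ shows that
$$
\text{for all } j<j',\ \text{ there is a residual path from } x_j \text{ to } y_{j'} \text{ inside } S_{j'}\setminus S_j. \tag{6}
$$

Let $X_j$ be the cluster containing $e_j$.

**Claim 4.4.** *Each $Q\in\mathcal Q$ shares an arc with at most $(4k+1)(4r+6)$ distinct clusters among $X_1,\dots,X_L$.*

*Proof.* Suppose not. Choose one index $j$ for each such cluster, and list the chosen indices in increasing order. Starting with the first, mark every $(4r+6)$-th one as a *separator*, until there are $4k+2$ separators. Between two consecutive separators lie $4r+5$ chosen indices. We call the first $2r+2$ of them *early*, the next one *middle*, and the last $2r+2$ *late*.

Let $\Psi\subseteq\Phi$ be the union of the sets $B_\sigma$ over all separators $\sigma$. Then $S_\sigma$ is $\Psi$-closed for every separator $\sigma$. Write $i_j$ for the position of $S_j$ on $Q$. These positions are nondecreasing in $j$.

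*Step 1: if $\mu$ is a middle index, then no $\Psi$-closed cut has position $i_\mu$.*

Suppose $Z$ is such a cut. Put $i=i_\mu$, and let $\sigma<\mu<\sigma'$ be the neighboring separators. Call a cluster *exceptional* if it is mixed for $S_\mu$, is mixed for $Z$, or contains the arc $(q_i,q_{i+1})$. By Lemma 4.2 there are at most $2r+1$ exceptional clusters. So between $\sigma$ and $\sigma'$ there are an early index $j$ and a late index $j'$ whose clusters are not exceptional.

The head $y_j$ lies in $S_j\subseteq S_\mu$. So $X_j$ is not ahead of $S_\mu$, and hence is behind it. An arc $(q_h,q_{h+1})$ of $Q$ in $X_j$ therefore has $h\le i$, and in fact $h<i$. Its head is then in $Z$. So $X_j$ is not ahead of $Z$, and hence is behind it. In particular, $x_j\in Z$.

Symmetrically, the tail $x_{j'}$ lies outside $S_{j'}\supseteq S_\mu$, so $X_{j'}$ is ahead of $S_\mu$. An arc $(q_h,q_{h+1})$ of $Q$ in $X_{j'}$ therefore has $h>i$, and its tail is outside $Z$. So $X_{j'}$ is not behind $Z$, and hence is ahead of it. In particular, $y_{j'}\notin Z$.

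By (6), a residual path from $x_j$ to $y_{j'}$ lies inside $S_{\sigma'}\setminus S_\sigma$. None of its arcs comes from $\Psi$, because every residual arc coming from $\Psi$ starts in $S_\sigma$ or ends outside $S_{\sigma'}$. Yet this path leaves $Z$, contradicting that $Z$ is $\Psi$-closed.

*Step 2: counting breakpoints.*

Consider the function
$$
F=\bigl(T^Q_{\tau,\Psi}-T^Q_{0,\Psi}\bigr)-\bigl(T^Q_{\tau,\Phi}-T^Q_{0,\Phi}\bigr).
$$
Both $\Psi$ and $\Phi$ are untouched at time $\tau$. By Lemma 3.3, $F$ has at most $8k$ breakpoints.

Fix any $j\le L$. Since $S_j$ is $\Phi$-closed, (4) gives $T^Q_{\tau,\Phi}(i_j)=|f|$, and (5) gives $T^Q_{0,\Phi}(i_j)<\lambda_0+K$. As $\Phi$ is disjoint from $\Gamma_Q$, Lemma 3.2 then implies $T^Q_{0,\Phi}(i_j)\ge T^Q_{0,\emptyset}(i_j)$. We also have $T^Q_{0,\Phi}\le T^Q_{0,\Psi}\le T^Q_{0,\emptyset}$, so these three profiles agree at $i_j$. Consequently,
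$$
F(i_j)=T^Q_{\tau,\Psi}(i_j)-|f|.
$$

By (4), this is zero when $j$ is a separator. By (4) and Step 1, it is positive when $j$ is a middle index. Separators and middle indices alternate, and their positions are nondecreasing. Thus $F$ has at least $2(4k+1)$ breakpoints, a contradiction. ∎

We return to the lemma. An opened cluster meets no later $B_j$, so a cluster $X$ occurs at most $b(X)$ times in the sequence $X_1,\dots,X_L$. By Lemma 2.6(2), $X$ shares an arc with at least $b(X)$ paths of $\mathcal Q$. Summing over the distinct clusters in the sequence and applying Claim 4.4,
$$
L\le\sum_X b(X)\le|\mathcal Q|\,(4k+1)(4r+6)=\hat O\bigl(w^{1/8+3/16+1/8}\bigr)=\hat O(w^{7/16}).\qquad\blacksquare
$$

### 4.4 Running Time

*Proof of Theorem 4.1.* Each update makes at most two searches, so it suffices to bound the time of one search.

The unfrozen part of $D_\tau$ is stored in its own adjacency lists. It consists of:

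- the $\hat O(nd)$ loose arcs and the arcs of $R$;
- the certificates, with at most $|\mathcal Q|Kn$ arcs;
- the forests $N$, with at most $Kn$ edges;
- $O((|\mathcal Q|+1)n)$ infinite arcs; and
- $O(kn)$ edges that were updated or used by an augmenting path during the phase.

Its total size is $\hat O(nw^{7/16})$. The graph search is resumed in each round rather than restarted, and a newly usable arc is examined at once if its tail has already been reached. So Step 1 takes total time linear in the number of arcs that ever become usable.

For Step 2, compute in every cluster the volumes of its nodes inside and outside $S_j$. This takes $O(n\log n)$ time in total. Then scan the arcs incident to the side of smaller volume in each cluster. This finds all cluster arcs crossing $S_j$, including $B_j$. By Lemmas 2.5 and 4.2, it scans at most $\sum_X\delta_X(S_j)/\phi\le130w/\phi$ arcs. So Steps 2 and 3 take $\hat O(n)$ time per round and add $O(w)$ usable arcs.

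Opening a cluster $X$ handles at most $|X|\le d^2b(X)$ arcs, which we charge to the $b(X)$ increments of its counter. Only mixed clusters are incremented, so the charge per round is at most $rd^2=\hat O(w)$.

By Lemma 4.3, the whole search takes $\hat O(nw^{7/16})$ time. The edges crossing the returned cut are the frozen ones found in the last execution of Step 2, together with those found by scanning the unfrozen edges. ∎

## 5 The Full Dynamic Algorithm

*Proof of Theorem 1.3.* We describe how to start a phase, how to recover the true minimum cut, and how to obtain worst-case bounds.

**Starting a phase.** By Lemma 2.4, the last graph $H_\tau$ of the previous phase is a subgraph of the current graph with the same value of $\lambda$. It has $O(n\sqrt w)$ edges. We compute in it a maximum flow of minimum total length, using Theorem 2.1. This flow is acyclic and serves as $f_0$. In the first phase we use the input graph instead, at a cost of $\hat O(m+n)$.

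We maintain a spanning forest of the whole graph by Theorem 2.2. To compute $N$, delete the edges of $A$ from this data structure. Then read and delete the current forest $K$ times, and finally reinsert all deleted edges. This takes $\hat O(n\sqrt w+Kn)$ time. The clusters are computed by Lemma 2.5.

Next we create $\Theta(\log n)$ independent *copies*. Each copy samples its own $\mathcal Q$ and $R$, computes its certificates by Lemma 3.2, and runs the algorithm of Section 4. Starting a phase thus takes total time
$$
\hat O(w^{1/8}\cdot n\sqrt w)=\hat O(nw^{5/8}).
$$
A copy that exceeds a stated time bound is discarded for the rest of the phase. By Lemma 2.6, with high probability this never happens.

**Answering.** Every copy returns a cut $S$ and its value $\delta_{H_\tau}(S)$. We report the returned cut of smallest value, breaking ties by the number of vertices.

Fix the update sequence in advance. Then $f_0$, its flow paths and the graphs $H_\tau$ do not depend on any random choices. Let $S^*$ be the minimal minimum cut of $G_\tau$. By Lemma 2.4, it is also the minimal minimum cut of $H_\tau$. We have
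$$
\delta_{H_0}(S^*)\le\lambda(H_\tau)+\tau\le\lambda_0+2k,
$$
so $\beta_A(S^*)\le k$ by (2).

Thus at most $k$ flow paths contain a backward arc for $S^*$. In each copy, $S^*$ is therefore invalid with probability at most $k\rho\le1/2$. With high probability it is valid in some copy. In that copy it is the minimal minimum cut of $D_\tau$, so it is returned. Every other cut has larger value or strictly contains $S^*$, and hence we report $S^*$. By Lemma 2.4, its value and its crossing edges are the same in $H_\tau$ and $G_\tau$. A union bound covers polynomially many updates.

We report vertices and edges in sorted order, so the correct answer is determined by the current graph. To handle an adaptive adversary, fix its randomness and consider the update sequence it produces when all answers are correct. This is a fixed sequence. With high probability the algorithm answers all of it correctly, and then the actual interaction coincides with it.

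**Worst-case time.** We run two instances, each with its own copy of the graph, whose phases are offset by $k/2$ updates. An instance divides each phase into three parts.

1. During the first $k/4$ updates, it performs the work of starting the phase in equal portions and queues the arriving updates.
2. During the next $k/4$ updates, it processes two updates at a time and so empties the queue.
3. During the last $k/2$ updates, it is up to date and supplies the answers.

Both instances are initialized during preprocessing. The first supplies the answers throughout its first phase, and the second ends its first phase after $k/2$ updates. From then on, one of them is always up to date. The worst-case update time is
$$
\hat O\bigl(nw^{5/8}/k+nw^{7/16}\bigr)=\hat O(nw^{7/16}),
$$
and the preprocessing time is $\hat O(m+nw^{5/8})$. ∎

## 6 Conclusions

We have shown that an exact minimum $s,t$-cut of a simple graph can be maintained in $n^{23/16+o(1)}$ time per update, which is polynomially less than the time needed to read a maximum flow in the worst case.

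We have no reason to believe that this exponent is optimal. The analysis loses a factor of about $w/d^2$ in three places: in computing one certificate per sampled path, in summing Claim 4.4 over these paths, and in discarding the mixed clusters within that claim. The main remaining question is whether $n^{1+o(1)}$ update time is possible. It would also be interesting to derandomize the algorithm, and to break the $n^{3/2}$ barrier for all pairs simultaneously.
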